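\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Ind}{\boldsymbol 1}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lsp}{Lsp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ssupp}{sing\,supp}

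\begin{document}

\title[The Poisson relation without conjugate points]{Degenerate closed geodesics in the wave trace, the Poisson relation without conjugate points, and spectral rigidity in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed Riemannian manifold without conjugate points, and in particular in nonpositive curvature, the wave trace is singular at the length of every closed geodesic. Thus the Poisson relation is an equality, and the Laplace spectrum determines the length spectrum within this class. No nondegeneracy or clean intersection hypothesis is made. The proof adapts Molchanov's method for heat kernels at the cut locus. On an arbitrary closed manifold, it detects any length at which all closed geodesics are local minimizers.

As an application, we extend the spectral rigidity theorems of Guillemin--Kazhdan and Croke--Sharafutdinov to a class of nonpositively curved manifolds whose geodesic flows need not be Anosov, including all real-analytic ones without flat planes. For this we also prove local marked length spectrum rigidity for these manifolds, by an argument that uses neither the Liv\v{s}ic theorem nor the Pestov identity.
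\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The relationship between Laplace eigenvalues and lengths of closed geodesics has been studied through trace formulas for more than fifty years. Those formulas come from stationary phase, so they apply when the closed geodesics are nondegenerate or come in nondegenerate families. Here we study minimizing closed geodesics with no such assumption. Our tool is the method of Molchanov \cite{Molchanov}, in the form developed by Neel and Sacchelli \cite{NS} to estimate heat kernels between points joined by arbitrarily degenerate sets of minimizers. This section gives the background and states the main results.

\subsection{The wave trace and the length spectrum}

Throughout, $(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $n\geq 2$, with distance $d$ and universal cover $\tilde M$. Let $0=\lambda_0^2<\lambda_1^2\leq\cdots$ be the eigenvalues of $-\Delta$ on functions, and let $p_t(x,y)$ be the kernel of $\e^{t\Delta}$. The \emph{wave trace} is the tempered distribution
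\[
w(s)=\sum_{j\geq 0}\cos(s\lambda_j).
\]
The \emph{length spectrum} $\Lsp(M)$ is the set of lengths of nonconstant closed geodesics, iterates included. For a free homotopy class $c$, we let $\ell_g(c)$ be the infimum of the lengths of loops in $c$. The function $\ell_g$ is the \emph{marked length spectrum}.

Following Colin de Verdi\`ere \cite{CdV}, Chazarain \cite{Chazarain} and Duistermaat and Guillemin \cite{DG} proved the \emph{Poisson relation}
\begin{equation}\label{Eqn:Poisson}
(0,\infty)\cap\ssupp w\subset \Lsp(M).
\end{equation}
It is a long-standing problem to decide when \eqref{Eqn:Poisson} is an equality, and when the eigenvalues determine $\Lsp(M)$; see Problems 1 and 2 of Sutton \cite{Sutton}. Equality is known for generic metrics, for compact rank-one symmetric spaces, and in negative curvature \cite{DG,Sutton}. It is also known for locally symmetric spaces of noncompact type \cite{DKV}, flat manifolds \cite{Cianci}, and generic bi-invariant metrics \cite{Sutton}. In each case the periodic orbits form clean submanifolds, and one checks that their contributions do not cancel. Cancellation is a real concern: for convex billiards, Koval and Vig \cite{KV} produce it to any finite order.

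In nonpositive curvature, cleanness already fails on a surface containing a flat cylinder, or a closed geodesic along which the curvature vanishes to infinite order. The results we know of that go beyond cleanness concern special situations. Popov \cite{Popov} studies the contribution of a degenerate orbit. Hezari and Zelditch \cite{HZ} treat nearly circular domains, and Henheik, Kaloshin, Li and Vig \cite{HKLV} treat the rotational lengths of Liouville tori under a noncoincidence condition. Recently, Li, Wu and Zhou \cite{LWZ} used the regularity of the wave trace to exclude very short closed geodesics in isospectral families of three-manifolds.

\subsection{Minimizing geodesics and the Molchanov method}

Our first result answers both questions for all manifolds without conjugate points.

\begin{theorem}\label{THM:Poisson}
If $M$ has no conjugate points, in particular if its sectional curvature is nonpositive, then
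\[
(0,\infty)\cap\ssupp w=\Lsp(M).
\]
\end{theorem}

This is a consequence of a criterion valid on every closed manifold. Call a closed geodesic a \emph{local minimizer} if no piecewise smooth loop sufficiently $C^0$-close to it is shorter. The minimum need not be strict.

\begin{theorem}\label{THM:Local}
Let $\ell\in\Lsp(M)$, and suppose that every closed geodesic of length $\ell$ is a local minimizer. Then there is no neighborhood of $\ell$ on which $w$ is an integrable function.
\end{theorem}

The conclusion is sharp, since nondegenerate local minimizers contribute Dirac masses \cite{DG}. Note that $\ell$ is allowed to be an accumulation point of $\Lsp(M)$.

Molchanov's method uses the Chapman--Kolmogorov equation to write $p_t(x,y)$ as an integral over midpoints, whose phase is the hinged energy $\frac12(d(x,\cdot)^2+d(\cdot,y)^2)$. As shown in \cite[Section 4.3]{NS}, this phase can have essentially any smooth singularity, so no asymptotic expansion should be expected. The observation we take from \cite[Section 3.3]{NS} is that a sharp lower bound needs no expansion. It needs only a positive amplitude and a quadratic upper bound on the phase near a minimum.

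We apply this to loops with $N$ hinges. Products of heat parametrices along broken geodesic loops were introduced by Colin de Verdi\`ere \cite{CdV}, who evaluated them by stationary phase. We instead keep track of exact supports, using finite propagation speed. The part of the wave trace coming from local minimizers of length $\ell$ then vanishes identically before time $\ell$. If it were smooth, it would vanish to infinite order at $\ell$, and the lower bound rules this out.

\subsection{Isospectral sets and spectral rigidity}

Theorem \ref{THM:Poisson} has the following direct consequences.

\begin{corollary}\label{Cor:Isospectral}
Among closed manifolds without conjugate points, the following hold.
\begin{enumerate}[(i)]
\item Isospectral manifolds have the same length spectrum and the same injectivity radius.
\item An isospectral set contains only finitely many homotopy types and, if $n\geq5$, only finitely many diffeomorphism types.
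\item The marked length spectrum is constant along any $C^0$-continuous path of isospectral metrics.
\end{enumerate}
\end{corollary}

In negative curvature, finiteness as in (ii) is due to Brooks, Perry and Petersen \cite{BPP}. Statement (iii) is the usual first step towards \emph{spectral rigidity}, meaning the absence of nontrivial isospectral deformations. Rigidity was proved by Guillemin and Kazhdan \cite{GK} for negatively curved surfaces and by Croke and Sharafutdinov \cite{CS} for negatively curved manifolds. See \cite{PSU} for Anosov surfaces, \cite{DDMO} for a recent local result under a separation hypothesis on the lengths, and \cite{Kuwabara} for flat metrics. Outside the flat case, these arguments rely on uniform hyperbolicity, both for the trace formula and for the Liv\v{s}ic theorem. We replace it by the following condition. A \emph{flat strip} of width $r>0$ is an isometric copy of $\R\times[0,r]$ in $\tilde M$, and a \emph{flat plane} is an isometric copy of $\R^2$.

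\begin{definition}\label{Def:Few}
A metric of nonpositive sectional curvature on $M$ has \emph{few flat strips} if $\tilde M$ contains no flat plane and, for every $x\in\tilde M$, the unit vectors at $x$ whose geodesics bound a flat strip form a null set in the unit sphere $S_x\tilde M$.
\end{definition}

This holds if there are no flat strips at all, as is the case when the geodesic flow is Anosov. It holds for every real-analytic metric of nonpositive curvature without flat planes, since a flat strip would extend to a plane. It also allows open regions filled with parallel geodesics; see Example \ref{Ex:Tube}.

\begin{theorem}\label{THM:Rigidity}
Let $g_\theta$, $\theta\in[0,1]$, be a $C^3$-continuous path of isospectral metrics without conjugate points on $M$, and let $g_0$ have nonpositive curvature. Suppose that $g_0$ has few flat strips, or that $M$ is an orientable surface of genus at least two. Then every $g_\theta$ is isometric to $g_0$.
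\end{theorem}

For surfaces, this follows from Corollary \ref{Cor:Isospectral} and a theorem of Croke, Fathi and Feldman \cite{CFF}. In higher dimensions we need a new geometric result.

\begin{theorem}\label{THM:Volume}
Let $g_0$ have nonpositive curvature and few flat strips. Then $g_0$ has a $C^3$-neighborhood in which every smooth metric $g$ with $\ell_g\geq\ell_{g_0}$ satisfies $\Vol(g)\geq\Vol(g_0)$, with equality only if $g$ is isometric to $g_0$.
\end{theorem}

Guillarmou and Lefeuvre \cite{GL} proved this by microlocal methods when the geodesic flow of $g_0$ is Anosov, in a $C^k$-neighborhood with $k$ growing with the dimension. As in \cite{CDS,GL}, we put $g$ in divergence-free gauge and expand the volume to second order. As in Katok's argument for conformal metrics \cite{Katok}, we average a length inequality over the Liouville measure. The new point is that the average is taken along a different volume-preserving flow, built from $g-g_0$, whose orbits are controlled by convexity.

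We do not prove Theorem \ref{THM:Rigidity} in dimensions $n\geq3$ for all metrics of nonpositive curvature. In particular, graph manifolds, which contain flat planes, are not covered. Theorem \ref{THM:Poisson} and Corollary \ref{Cor:Isospectral} have no such restriction.

\section{A gluing formula for the wave trace}\label{Sect:Gluing}

In this section $M$ is arbitrary. We express the wave trace on any bounded time interval as an integral over a finite-dimensional space of loops.

\subsection{Background results}

Distributions on $\R$ supported in $[0,\infty)$ form an algebra under convolution. The restriction of a convolution to $(-\infty,\Lambda)$ depends only on the restrictions of its factors to that interval. For tempered elements, we write $\Lap f(z)=\int \e^{-z\sigma}f(\sigma)\diff\sigma$, $z>0$, for the Laplace transform, which is injective. Let
\[
Y_a(\sigma)=\frac{\sigma_+^{a-1}}{\Gamma(a)},
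\]
defined for all real $a$ by analytic continuation. Then $Y_a*Y_b=Y_{a+b}$, $Y_0=\delta_0$, and $\Lap Y_a=z^{-a}$. Since $Y_a$ is smooth away from $0$, convolution with $Y_a$ is \emph{pseudolocal}: if $f$ is smooth on an open set, then so is $Y_a*f$.

Fix $\rho>0$ smaller than the injectivity radius. We use two classical properties of the kernel of $\cos(s\sqrt{-\Delta})$, for which we refer to \cite[Sections 17.4--17.5]{Hormander} and \cite[Chapters 2--3]{Sogge}. First, it vanishes for $|s|<d(x,y)$. Second, we have the Hadamard parametrix. There are smooth functions $u_k$ on a neighborhood of $\{d(x,y)\leq\rho\}$, with $u_0>0$, such that for every $j$ and all large $m$ the kernel equals
\begin{equation}\label{Eqn:Hadamard}
|s|\sum_{k<m}u_k(x,y)\,Y_{k-\frac{n-1}{2}}\bigl(s^2-d(x,y)^2\bigr)+r_m(s,x,y)\qquad\text{for } |s|<\rho,
\end{equation}
with $r_m\in C^j((-\rho,\rho)\times M\times M)$.

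To work with continuous functions, we fix $q=n+2$ and set
\[
\kappa(\sigma)=\pi^{-1/2}\int_\R Y_{q-\frac12}(\sigma-s^2)\cos\bigl(s\sqrt{-\Delta}\bigr)\diff s .
\]

\begin{lemma}\label{Lem:Kappa}
The kernel $\kappa(\sigma,x,y)$ is continuous on $\R\times M\times M$, is polynomially bounded in $\sigma$, and vanishes for $\sigma\leq d(x,y)^2$. Its Laplace transform in $\sigma$ is $z^{-q}p_{1/(4z)}(x,y)$. Moreover, for every $j$ and all large $m$, the function
\[
\kappa(\sigma,x,y)-\pi^{-1/2}\sum_{k<m}u_k(x,y)\,Y_{q-\frac n2+k}\bigl(\sigma-d(x,y)^2\bigr)
\]
has $j$ derivatives in $\sigma$, all jointly continuous on $(-\infty,\rho^2)\times M\times M$.
\end{lemma}

\begin{proof}
For $\sigma>0$, the operator $\kappa(\sigma)$ multiplies an eigenfunction of frequency $\lambda$ by $\sigma^{q-1}F(\lambda\sqrt\sigma)$, where $F$ is a constant times the Fourier transform of $(1-s^2)_+^{q-3/2}$. For $\lambda>0$, this multiplier is bounded by $C\sigma^{(q-1)/2}\lambda^{1-q}$. Orthonormal eigenfunctions satisfy $\sum_{\lambda_i\leq\lambda}\phi_i(x)^2\leq C(1+\lambda)^n$, and $q-1>n$. So the eigenfunction expansion of $\kappa$ converges locally uniformly, which gives continuity and the polynomial bound. The vanishing follows from finite propagation speed. The Laplace transform follows from
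\begin{equation}\label{Eqn:Gauss}
\int_\R\e^{-zs^2}\cos(s\lambda)\diff s=(\pi/z)^{1/2}\,\e^{-\lambda^2/(4z)} .
\end{equation}

For the last claim, insert \eqref{Eqn:Hadamard} in the definition of $\kappa$ and substitute $\tau=s^2$. By the rule $Y_a*Y_b=Y_{a+b}$, the sum in \eqref{Eqn:Hadamard} produces the stated sum. The remainder contributes the convolution of $\pi^{-1/2}Y_{q-1/2}$ with $\tau^{-1/2}r_m(\sqrt\tau,x,y)\Ind_{\tau>0}$. Now $r_m$ vanishes for $|s|<d(x,y)$. Hence its $s$-derivatives vanish at $s=0$ when $x\neq y$, and by continuity also when $x=y$. It follows that $\tau^{-1/2}r_m(\sqrt\tau,x,y)\Ind_{\tau>0}$ has any prescribed number of continuous $\tau$-derivatives on $(-\infty,\rho^2)$ once $m$ is large. The same is then true of the convolution.
\end{proof}

\subsection{The hinged energy of a loop}

Fix an integer $N\geq3$. For $x=(x_1,\ldots,x_N)\in M^N$, with indices taken modulo $N$, define the \emph{hinged energy}
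\[
h(x)=N\sum_{i=1}^N d(x_i,x_{i+1})^2 .
\]
Let $\Lambda=N\rho^2$ and $\Omega=\{h<\Lambda\}$. On $\Omega$, consecutive points are less than $\rho$ apart. Thus $h$ is smooth there, and each $x\in\Omega$ determines a broken geodesic loop. By the Cauchy--Schwarz inequality, this loop has length at most $\sqrt{h(x)}$. The gradient of $h$ in $x_i$ is $-2N(\exp_{x_i}^{-1}x_{i+1}+\exp_{x_i}^{-1}x_{i-1})$. Hence, for $0<\ell^2<\Lambda$, the critical points with value $\ell^2$ are exactly the $N$-tuples of equally spaced points along closed geodesics of length $\ell$.

For $x\in M^N$, let $\Phi_x$ be the convolution of the $N$ functions
\[
\sigma\mapsto N^{q-1}\kappa(\sigma/N,x_i,x_{i+1}),\qquad i=1,\ldots,N .
\]
For $\chi\in C^\infty(M^N)$, let
\[
\Phi^\chi(\sigma)=\int_{M^N}\chi(x)\Phi_x(\sigma)\diff x .
\]
Finally, let $W$ be the pushforward of $w$ under $s\mapsto s^2$. It is supported in $[0,\infty)$, and $W(\sigma)=\sigma^{-1/2}w(\sqrt\sigma)$ on $(0,\infty)$. We set
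\[
\nu=Nq-\tfrac12\qquad\text{and}\qquad \beta=Nq-\tfrac{Nn}{2}.
\]

\begin{proposition}[Gluing formula]\label{P:Gluing}
We have $\Phi^1=\pi^{-1/2}\,Y_\nu*W$. The function $\Phi_x(\sigma)$ is jointly continuous and vanishes for $\sigma\leq h(x)$. There are smooth functions $A_k$ on $\Omega$, with $A_0>0$, such that for every $j$ and all large $m$,
\begin{equation}\label{Eqn:Expansion}
\Phi_x(\sigma)=\sum_{k<m}A_k(x)\,Y_{\beta+k}\bigl(\sigma-h(x)\bigr)+R_m(\sigma,x),
\end{equation}
where $R_m$ has $j$ derivatives in $\sigma$, all jointly continuous on $(-\infty,\Lambda)\times\Omega$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:Kappa}, the $i$th factor of $\Phi_x$ has Laplace transform $z^{-q}p_{1/(4Nz)}(x_i,x_{i+1})$. The Chapman--Kolmogorov equation and \eqref{Eqn:Gauss} then give
\[
\Lap\Phi^1(z)=z^{-Nq}\int_M p_{1/(4z)}(y,y)\diff y=\pi^{-1/2}z^{-\nu}\Lap W(z),
\]
which proves the first claim. The $i$th factor is continuous and vanishes for $\sigma\leq Nd(x_i,x_{i+1})^2$, which proves the second.

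For $\sigma<\Lambda$, the expansion of Lemma \ref{Lem:Kappa} applies to every factor, and $Y_a(\sigma/N-d^2)=N^{1-a}Y_a(\sigma-Nd^2)$. Convolving the terms with indices $k_1,\ldots,k_N$ gives a positive constant times
\[
Y_{\beta+k_1+\cdots+k_N}\bigl(\sigma-h(x)\bigr)\prod_i u_{k_i}(x_i,x_{i+1}).
\]
Collecting these terms defines the $A_k$ and shows that $A_0>0$. Any convolution involving a remainder has $j$ continuous derivatives, since they can all be put on that remainder. So do the terms with $k_1+\cdots+k_N\geq m$, when $m$ is large.
\end{proof}

\subsection{Localization}

As with the midpoint set in Molchanov's method, only a neighborhood of the critical set of $h$ matters.

\begin{lemma}\label{Lem:Localize}
Let $0<\sigma_0<\Lambda$, and suppose that the support of $\chi$ contains no critical point of $h|_\Omega$ with value $\sigma_0$. Then $\Phi^\chi$ is smooth near $\sigma_0$.
\end{lemma}

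\begin{proof}
Choose $\Lambda'\in(\sigma_0,\Lambda)$. Only the compact set $\{h\leq\Lambda'\}$ contributes to $\Phi^\chi$ on $(-\infty,\Lambda')$, so we may assume that $\chi$ has compact support in $\Omega$. By compactness, there is an open interval $I\subset(0,\Lambda')$ around $\sigma_0$ such that $\diff h\neq0$ on $h^{-1}(I)\cap\operatorname{supp}\chi$. The pushforward $\mu_k$ of $\chi A_k\diff x$ under $h$ therefore has a smooth density on $I$. By \eqref{Eqn:Expansion}, $\Phi^\chi$ differs on $I$ from $\sum_{k<m}Y_{\beta+k}*\mu_k$ by a $C^j$ function. This sum is smooth on $I$ by pseudolocality, and $j$ is arbitrary.
\end{proof}

\section{Singularities at minimizing closed geodesics}

\subsection{A universal lower bound}

We now combine localization with the positivity of $A_0$.

\begin{proof}[Proof of Theorem \ref{THM:Local}]
Choose $N$ so large that $\ell^2<\Lambda$. We proceed in three steps.

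\emph{Step 1: localization.} Let $K$ be the set of critical points of $h$ with value $\ell^2$, which is compact and nonempty. If $x$ is close to a point of $K$, then its broken geodesic loop is $C^0$-close to a closed geodesic of length $\ell$. By hypothesis the loop has length at least $\ell$, and so $h(x)\geq\ell^2$. We can thus choose $\chi\in C_c^\infty(\Omega)$ such that $\chi\geq0$, $\chi=1$ near $K$, and $h\geq\ell^2$ on the support of $\chi$. Then $\Phi^\chi$ vanishes on $(-\infty,\ell^2]$, while $\Phi^{1-\chi}$ is smooth near $\ell^2$ by Lemma \ref{Lem:Localize}.

\emph{Step 2: the lower bound.} Take $j\geq\beta$ in \eqref{Eqn:Expansion}. The remainder vanishes for $\sigma\leq h(x)$, so by Taylor's theorem it is $O((\sigma-h(x))_+^\beta)$. This holds uniformly for $x\in\operatorname{supp}\chi$ and $\sigma$ near $\ell^2$, and the terms with $k\geq1$ satisfy the same bound. Since $A_0>0$ and $h\geq\ell^2$ on $\operatorname{supp}\chi$, there is $c>0$ such that, for all small $\tau>0$,
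\[
\Phi^\chi(\ell^2+\tau)\geq c\int\chi(x)\bigl(\ell^2+\tau-h(x)\bigr)_+^{\beta-1}\diff x .
\]
Sliding the $N$ points along one closed geodesic traces out an immersed curve in $K$. Along this curve, $h=\ell^2$ and $\diff h=0$. Hence $h\leq\ell^2+\tau/2$ on a tube of radius $c'\sqrt\tau$ around it, and this tube has volume at least $c''\tau^{(Nn-1)/2}$. Since $\beta-1+(Nn-1)/2=\nu-1$, we obtain
\begin{equation}\label{Eqn:Lower}
\liminf_{\tau\searrow0}\ \tau^{1-\nu}\,\Phi^\chi(\ell^2+\tau)>0 .
\end{equation}

\emph{Step 3: conclusion.} Let $W^\chi=\pi^{1/2}Y_{-\nu}*\Phi^\chi$, which is supported in $[\ell^2,\infty)$. By Proposition \ref{P:Gluing}, we have $W-W^\chi=\pi^{1/2}Y_{-\nu}*\Phi^{1-\chi}$, and this is smooth near $\ell^2$ by pseudolocality. Suppose that $w$ is integrable near $\ell$. Then $W$, and hence $W^\chi$, is integrable near $\ell^2$. It follows that
\[
|\Phi^\chi(\ell^2+\tau)|=\pi^{-1/2}\,|Y_\nu*W^\chi(\ell^2+\tau)|\leq C\tau^{\nu-1}\int_{\ell^2}^{\ell^2+\tau}|W^\chi(\sigma)|\diff\sigma=o(\tau^{\nu-1}),
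\]
contradicting \eqref{Eqn:Lower}.
\end{proof}

\subsection{Manifolds without conjugate points}

\begin{proof}[Proof of Theorem \ref{THM:Poisson}]
By \eqref{Eqn:Poisson} and Theorem \ref{THM:Local}, it suffices to recall why every closed geodesic is shortest in its free homotopy class. Since there are no conjugate points, the exponential maps of $\tilde M$ are diffeomorphisms, and all geodesics of $\tilde M$ are minimizing. Lift a closed geodesic of length $\ell$ to a geodesic through $x\in\tilde M$, and let $\gamma$ be the corresponding deck transformation. For every $y\in\tilde M$ and $k\geq1$,
\[
k\ell=d(x,\gamma^kx)\leq 2d(x,y)+k\,d(y,\gamma y).
\]
Letting $k\to\infty$ gives $d(y,\gamma y)\geq\ell$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Isospectral}]
The first half of (i) is immediate from Theorem \ref{THM:Poisson}. The second follows from Klingenberg's lemma, by which the injectivity radius of a closed manifold without conjugate points is $\frac12\min\Lsp(M)$.

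By Weyl's law, the dimension and the volume are also spectral invariants. Closed $n$-manifolds with a fixed positive lower bound on the injectivity radius and a fixed upper bound on the volume fall into finitely many homotopy types \cite{Yamaguchi}, and into finitely many diffeomorphism types if $n\geq5$ \cite{GPW}. This gives (ii).

For (iii), let $g_\theta$ be such a path and $c$ a nontrivial class. The function $\theta\mapsto\ell_{g_\theta}(c)$ is continuous, and by (i) it takes values in $\Lsp(M,g_0)$. By the preceding proof, this set consists of values of $\ell_{g_0}$, so it is countable. Hence the function is constant.
\end{proof}

\begin{remark}
If $M$ has no conjugate points and $M'$ is an arbitrary closed manifold isospectral to $M$, then Theorem \ref{THM:Poisson} and \eqref{Eqn:Poisson} still give $\Lsp(M)\subset\Lsp(M')$.
\end{remark}

\section{Spectral rigidity}

Until the proof of Theorem \ref{THM:Rigidity}, $g_0$ is a fixed metric of nonpositive curvature with few flat strips. Norms, distances, covariant derivatives and the unit tangent bundle $SM$ refer to $g_0$ unless otherwise indicated.

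\subsection{Curves that follow a parallel field}

We use the following standard facts about $\tilde M$; see \cite[Chapters II.2 and II.6]{BH}. The distance to a closed convex set $C$ is a convex function, and the nearest-point projection onto $C$ is $1$-Lipschitz. A complete geodesic at bounded distance from $C$ is at a constant distance $r$ from it. If $r>0$, then the geodesic and its projection bound a flat strip of width $r$. Finally, every nontrivial deck transformation translates some geodesic, called an \emph{axis}, by $\ell_{g_0}(c)$, where $c$ is the corresponding free homotopy class.

Since $M$ is compact, flat strips of unbounded width would have a flat plane as a limit. So we can fix $R>0$ such that there is no flat strip of width $R$. For $r>0$, let $S_r\subset SM$ be the set of vectors whose geodesic, lifted to $\tilde M$, bounds a flat strip of width $r$. This set is compact.

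\begin{definition}
An \emph{$\eps$-track} is a $C^1$ curve $(x,v):[0,T]\to SM$, with $T\geq1$, such that $v$ is parallel along $x$, $|\dot x-v|\leq\eps$, and the two endpoints are within $\eps$ of each other in the Sasaki metric.
\end{definition}

For small $\eps$, joining $x(T)$ to $x(0)$ by the shortest geodesic gives a loop, whose free homotopy class is the \emph{class} of the track. We lift the track to $S\tilde M$ and let $\gamma$ be the deck transformation with $d(\gamma x(0),x(T))\leq\eps$. We extend the lift from $[0,T)$ to $\R$ by $(x,v)(t+T)=\gamma\cdot(x,v)(t)$. The extension has jumps of size at most $\eps$ at the multiples of $T$.

\begin{lemma}\label{Lem:Shadow}
Let $r,\eta>0$, and let $V$ be an open neighborhood of $S_r$. If $\eps$ is small enough, then the following holds for every $\eps$-track. The deck transformation $\gamma$ is nontrivial. If $\alpha$ is a unit-speed axis of $\gamma$, and $\alpha(p(t))$ is the projection of $x(t)$ onto it, then for all $t\in[0,T)$,
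\begin{enumerate}[(a)]
\item $d(x(t),\alpha)\leq R$,
\item $|\dot p(t)|\geq1-\eta$,
\item $d(x(t),\alpha)\leq r$ whenever $(x,v)(t)\notin V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by compactness. Consider $\eps_j$-tracks with $\eps_j\to0$, and any times $t_j$. The velocity of a track in $SM$ differs from the geodesic vector field by at most $\eps_j$, and its jumps are at least one time unit apart. After applying deck transformations and passing to a subsequence, Gronwall's inequality shows that $(x_j,v_j)(t_j+\cdot)$ converges locally uniformly to $(\omega,\dot\omega)$, for some complete unit-speed geodesic $\omega$.

Let $C_j$ be the chosen axis of $\gamma_j$, or any point if $\gamma_j$ is trivial. Let $m_j=\sup_t d(x_j(t),C_j)$, which is finite by periodicity. Suppose that $m_j>R$ along a subsequence, and choose $t_j$ with $d(x_j(t_j),C_j)\geq m_j-1/j$. The sets $C'_j=\{d(\cdot,C_j)\leq m_j-R\}$ are convex, and
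\[
d(x_j(t),C'_j)\leq R\quad\text{for all }t,\qquad d(x_j(t_j),C_j')\geq R-1/j .
\]
Along a further subsequence, the translated sets converge to a closed convex set $C'$ with $d(\omega(t),C')\leq R=d(\omega(0),C')$ for all $t$. This produces a flat strip of width $R$, which is impossible. Hence $m_j\leq R$ for large $j$. Since $\omega$ is unbounded, $C_j$ cannot be a point for large $j$. This proves (a) and the nontriviality of $\gamma$.

Now suppose that (b) or (c) fails at times $t_j$. By (a), we may assume that the axes converge to a geodesic $\alpha$, and $\omega$ stays within distance $R$ of it. So $\omega$ and $\alpha$ have the same image, or they bound a flat strip of width $d(\omega(0),\alpha)$. In both cases the projection of $\omega$ onto $\alpha$ has unit speed. As $\dot x_j(t_j)\to\dot\omega(0)$, we get $|\dot p_j(t_j)|\to1$, so (b) holds for large $j$. If $(x_j,v_j)(t_j)\notin V$ for all $j$, then $\dot\omega(0)\notin S_r$. Hence $d(\omega(0),\alpha)<r$, and (c) also holds for large $j$. This is a contradiction.
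\end{proof}

\subsection{A second-order length estimate}

The next proposition says that a track exceeds the minimal length in its class only by an amount quadratic in $\dot x-v$. No derivative of $\dot x-v$ appears, and the leading constant will matter. Along a track, we write
\[
\dot x=bv+A,\qquad A\perp v .
\]

\begin{proposition}\label{P:Length}
There is a constant $C$, depending only on $g_0$, with the following property. For every $\eta\in(0,\frac12)$, there are $\eps\in(0,\eta)$ and an open set $V\subset SM$ such that $V$ meets every sphere $S_xM$ in a set of normalized measure at most $\eta$, and every $\eps$-track of class $c$ satisfies
\[
\ell_{g_0}(c)\geq\int_0^T\Bigl[\,|\dot x|-\bigl(1+C\eta+C\Ind_V(x,v)\bigr)|A|^2\Bigr]\diff t-C .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: two Hessian bounds.} For a geodesic $\alpha$ of $\tilde M$, let $\Pi$ be the projection onto $\alpha$. The function $\psi=\frac12d(\cdot,\alpha)^2$ is smooth and convex. Let $H=\Hess\psi$. We claim that, for every tangent vector $\xi$ at any point $y$,
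\begin{equation}\label{Eqn:HLower}
|\xi|^2-|\diff\Pi(\xi)|^2\leq2H(\xi,\xi).
\end{equation}
To see this, parametrize the geodesic from $\Pi(y)$ to $y$ by $[0,1]$, so that its final velocity is $\nabla\psi(y)$. Moving $y$ in the direction $\xi$ gives a Jacobi field $J$ with $J(0)=\diff\Pi(\xi)$, $J(1)=\xi$, and $\ip{J'(1)}{J(1)}=H(\xi,\xi)$. The geodesics of the variation all leave $\alpha$ orthogonally, so $\ip{J'(0)}{J(0)}=0$. In nonpositive curvature, $\ip{J'}{J}$ is nondecreasing. Therefore $|J(1)|^2-|J(0)|^2=2\int_0^1\ip{J'}{J}\leq2H(\xi,\xi)$, as claimed.

For the upper bound, note that on $\alpha$ the form $H$ is the squared norm of the normal component. By compactness of $M$, there are $C_0=C_0(g_0)$ and $r=r(\eta)>0$, independent of $\alpha$, such that
\begin{equation}\label{Eqn:HUpper}
H(\xi,\xi)\leq C_0|\xi|^2\ \text{ if } d(y,\alpha)\leq R,\qquad
H(\xi,\xi)\leq(1+\eta)|\xi|^2\ \text{ if } d(y,\alpha)\leq r .
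\end{equation}

\emph{Step 2: choice of $V$ and $\eps$.} Consider the measure of the intersection of $S_xM$ with the closed $\delta$-neighborhood of $S_r$. It is upper semicontinuous in $x$, and by Definition \ref{Def:Few} it decreases to $0$ as $\delta\searrow0$. By Dini's theorem the convergence is uniform. So a small open neighborhood $V$ of $S_r$ satisfies the required measure bound. Take $\eps<\eta$ as in Lemma \ref{Lem:Shadow}, and let $\alpha$ be an axis for the given track.

\emph{Step 3: convexity.} Since $v=(\dot x-A)/b$ is parallel and $H\geq0$, we have
\[
\frac{\diff}{\diff t}\ip{\nabla\psi}{v}=H(\dot x,v)=\frac{H(\dot x,\dot x)-H(\dot x,A)}{b}\geq\frac{H(\dot x,\dot x)-H(A,A)}{2b}.
\]
Along the track, $|\nabla\psi|\leq R$ and $|b-1|\leq\eta$. Integrating, and using \eqref{Eqn:HUpper} with Lemma \ref{Lem:Shadow}, we find
\begin{equation}\label{Eqn:Convexity}
\frac1{1+\eta}\int_0^TH(\dot x,\dot x)\diff t\leq\frac1{1-\eta}\int_0^T\bigl(1+\eta+C_0\Ind_V\bigr)|A|^2\diff t+4R .
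\end{equation}
On the other hand, $|\dot x|$ and $|\dot p|$ are both at least $1-\eta$, so \eqref{Eqn:HLower} gives
\[
|\dot x|-|\dot p|=\frac{|\dot x|^2-\dot p^2}{|\dot x|+|\dot p|}\leq\frac{H(\dot x,\dot x)}{1-\eta}.
\]
Finally, $\dot p$ has constant sign, $\gamma$ translates $\alpha$ by $\ell_{g_0}(c)$, and $\Pi$ is $1$-Lipschitz. Thus
\[
\int_0^T|\dot p|\diff t=|p(T)-p(0)|\leq\ell_{g_0}(c)+\eps .
\]
Combining the last two displays with \eqref{Eqn:Convexity} proves the proposition.
\end{proof}

\subsection{Local marked length spectrum rigidity}

We first recall the standard gauge, in the form we need; compare \cite{CDS,GL}.

\begin{lemma}\label{Lem:Gauge}
For every $\eps>0$, the metric $g_0$ has a $C^3$-neighborhood in which each $g$ admits a $C^2$ diffeomorphism $\phi$, homotopic to the identity, such that $f=\phi^*g-g_0$ is of class $C^1$ and satisfies $\dv f=0$ and $|f|\leq\eps$.
\end{lemma}

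\begin{proof}
For a small vector field $X$, let $\phi_X(x)=\exp_xX(x)$. The map $(X,g)\mapsto\dv(\phi_X^*g)$ is continuously differentiable near $(0,g_0)$, from $C^{2,1/2}\times C^3$ to $C^{0,1/2}$. Its derivative in $X$ at $(0,g_0)$ is the divergence of the Lie derivative of $g_0$. This is a self-adjoint elliptic operator whose kernel consists of the Killing fields. By Bochner's theorem, Killing fields of $g_0$ are parallel. A nonzero parallel field would split a line off $\tilde M$ and so produce a flat plane. The derivative is therefore invertible, and the implicit function theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Volume}]
Let $\eta>0$ be small, to be fixed at the end, and take $\eps$ and $V$ from Proposition \ref{P:Length}. By Lemma \ref{Lem:Gauge}, we may assume that $g=g_0+f$, where $f$ is $C^1$, $\dv f=0$, and $|f|\leq\eps$. We regard $f$ as a symmetric endomorphism, with $|f|^2=\tr f^2$. All implied constants below depend only on $g_0$.

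\emph{Step 1: the flow.} Let $B=I-\frac12f$, and consider the flow on $SM$ given by
\[
\dot x=Bv,\qquad \nabla_{\dot x}v=0 .
\]
Its generator is the horizontal lift of $Bv$. Computing at a point in a synchronous orthonormal frame, we see that its divergence with respect to the Liouville measure is $(\dv B)(v)=-\frac12(\dv f)(v)=0$. So the flow preserves the Liouville measure. Along its orbits,
\[
|\dot x-v|\leq\eps\qquad\text{and}\qquad |A|^2=\tfrac14\bigl(|fv|^2-\ip{fv}{v}^2\bigr).
\]

\emph{Step 2: averaging.} Define a bounded function on $SM$ by
\[
G=|Bv|_g-|Bv|+\bigl(1+C\eta+C\Ind_V\bigr)|A|^2 .
\]
By Poincar\'e recurrence, almost every orbit is an $\eps$-track on $[0,T]$ for arbitrarily large $T$. If $c$ is the class of such a track, the hypothesis gives
\[
\ell_{g_0}(c)\leq\ell_g(c)\leq\int_0^T|\dot x|_g\diff t+2\eps .
\]
Together with Proposition \ref{P:Length}, this yields $\int_0^TG\diff t\geq-C-2\eps$. Hence the Birkhoff averages of $G$ have a nonnegative limit almost everywhere. Writing $\bar G(x)$ for the average of $G$ over $S_xM$, we conclude that
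\begin{equation}\label{Eqn:Average}
\int_M\bar G\diff x\geq0 .
\end{equation}

\emph{Step 3: expansion.} We have
\[
\ip{fBv}{Bv}=\ip{fv}{v}-|fv|^2+O(|f|^3)\qquad\text{and}\qquad |Bv|^{-1}=1+\tfrac12\ip{fv}{v}+O(|f|^2).
\]
Expanding $|Bv|_g=(|Bv|^2+\ip{fBv}{Bv})^{1/2}$ then gives
\[
|Bv|_g-|Bv|=\tfrac12\ip{fv}{v}-\tfrac12|fv|^2+\tfrac18\ip{fv}{v}^2+O(|f|^3).
\]
Since $|f|\leq\eta$, it follows that
\[
G=\tfrac12\ip{fv}{v}-\tfrac14|fv|^2-\tfrac18\ip{fv}{v}^2+O\bigl((\eta+\Ind_V)|f|^2\bigr).
\]
The averages of $\ip{fv}{v}$, $|fv|^2$ and $\ip{fv}{v}^2$ over $S_xM$ are, respectively,
\[
\frac{\tr f}{n},\qquad\frac{|f|^2}{n},\qquad\frac{2|f|^2+(\tr f)^2}{n(n+2)},
\]
and the average of $\Ind_V$ is at most $\eta$. Therefore
\[
n\bar G\leq\tfrac12\tr f-\tfrac14|f|^2-\frac{|f|^2}{4(n+2)}+O(\eta|f|^2).
\]
The volume density of $g$ with respect to $g_0$ is
\[
\sqrt{\det(I+f)}=1+\tfrac12\tr f-\tfrac14|f|^2+\tfrac18(\tr f)^2+O(|f|^3).
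\]
Comparing the last two displays and using \eqref{Eqn:Average}, we obtain
\[
\Vol(g)-\Vol(g_0)\geq\Bigl(\frac1{4(n+2)}-C'\eta\Bigr)\int_M|f|^2\diff x ,
\]
where $C'$ depends only on $g_0$. We fix $\eta$ so that the coefficient is positive. Then $\Vol(g)\geq\Vol(g_0)$, and equality forces $f=0$. In that case the diffeomorphism of Lemma \ref{Lem:Gauge} is an isometry between the two original metrics.
\end{proof}

\subsection{Isospectral deformations}

\begin{proof}[Proof of Theorem \ref{THM:Rigidity}]
By Corollary \ref{Cor:Isospectral} and Weyl's law, neither $\ell_{g_\theta}$ nor $\Vol(g_\theta)$ depends on $\theta$.

On a closed orientable surface of genus at least two, a metric without conjugate points that has the same marked length spectrum as a metric of nonpositive curvature is isometric to it \cite[Theorem A]{CFF}. This settles the case of surfaces.

Now suppose that $g_0$ has few flat strips, and let $\Theta$ be the set of $\theta$ for which $g_\theta$ is isometric to $g_0$. If $\theta\in\Theta$, then $g_\theta$ also has nonpositive curvature and few flat strips. Applying Theorem \ref{THM:Volume} to $g_\theta$ shows that $\Theta$ is open. If $\theta_j\in\Theta$ and $\theta_j\to\theta$, then the isometries $(M,g_0)\to(M,g_{\theta_j})$ are uniformly bi-Lipschitz with respect to $g_0$. A subsequence converges to a distance-preserving bijection $(M,g_0)\to(M,g_\theta)$, which is a smooth isometry by the Myers--Steenrod theorem. So $\Theta$ is also closed, and $\Theta=[0,1]$.
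\end{proof}

We finish with an example, in every dimension, to which the Anosov theory does not apply.

\begin{example}\label{Ex:Tube}
In a closed hyperbolic $n$-manifold, a thin tube $\{r<r_0\}$ around a simple closed geodesic has, locally, the metric $\diff r^2+\cosh^2r\diff t^2+\sinh^2r\,g_{S^{n-2}}$. Fix $r_1\in(0,r_0)$. Replace $\cosh r$ by a smooth positive function $a(r)$ that is constant on $[0,r_1]$, satisfies $a''>0$ for $r>r_1$, and equals $\cosh r$ near $r_0$. By the curvature formulas for warped products, the new metric has nonpositive curvature, and it has negative curvature outside the core $\{r\leq r_1\}$. The core is locally the product of a hyperbolic ball and a line. So there are flat strips, and the geodesic flow is not Anosov. A geodesic bounding a flat strip must stay in the core, and hence is tangent to $\pm\partial_t$. Thus the metric has few flat strips, and Theorems \ref{THM:Poisson}, \ref{THM:Rigidity} and \ref{THM:Volume} all apply to it.
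\end{example}

\end{document}
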